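\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Pu}{\mathbb{P}^{\uparrow}}
\newcommand{\Eu}{\mathbb{E}^{\uparrow}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}

\title{Absolute continuity of the invariant measure\\ of critical affine recursions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the invariant Radon measure of the recursion $X_{n+1}=A_{n+1}X_n+B_{n+1}$ when the top Lyapunov exponent is zero. On the real line we prove that it is absolutely continuous for every non-degenerate law with slightly more than three logarithmic moments. This includes all non-degenerate finitely supported laws, with no separation or arithmetic condition. The same holds in $\R^d$ for similarities with commuting linear parts and no invariant proper affine subspace. For strongly irreducible and proximal linear parts, every one-dimensional marginal is absolutely continuous, provided the translation part is not a function of the linear part. The exponent three is optimal: we give critical recursions with all logarithmic moments of order less than three whose invariant measure is singular. The main tool is an abstract criterion for the absolute continuity of random series that are smoothed at all scales outside a sparse random set.
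\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main results}

Let $\gamma_n=(B_n,A_n)$, $n\geq1$, be independent random invertible affine maps $x\mapsto A_nx+B_n$ of $\R^d$, with common law $\mu$. They drive the Markov chain
\[
X_0^x=x,\qquad X^x_{n+1}=A_{n+1}X_n^x+B_{n+1}.
\]
Put $\Pi_n=A_1\cdots A_n$ and $R_n=\gamma_1\circ\cdots\circ\gamma_n$. The recursion is \emph{critical} if its top Lyapunov exponent $\lambda_1=\lim\frac1n\E\ln\|\Pi_n\|$ is zero. A Radon measure $m$ on $\R^d$ is \emph{invariant} if $m=\int\gamma_*m\,d\mu(\gamma)$.

Under moment and non-degeneracy assumptions, a critical recursion has exactly one invariant Radon measure up to a scalar, and its mass is infinite. This is due to Babillot, Bougerol and \'Elie \cite{BBE} on the line, and to Aoun, Brofferio and Peign\'e \cite{ABP1,ABP2} in higher dimension. These theorems leave open what the measure looks like locally. When $\mu$ is finitely supported, $m$ satisfies the same equation as a self-similar or self-affine measure, and the basic question is whether it has a density. For $\lambda_1<0$ this is a hard arithmetic problem, which contains that of Bernoulli convolutions. We show that for $\lambda_1=0$ arithmetic plays no role.

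Write $\ell(A)=\ln\max\{\|A\|,\|A^{-1}\|\}$.

\medskip
\noindent\textbf{Hypothesis M}: $\E\bigl[\ell(A_1)^3\ln(2+\ell(A_1))\bigr]<\infty$ \emph{and} $\E\bigl[(\ln^+|B_1|)^2\bigr]<\infty$.

\begin{theo}\label{th.line}
Let $d=1$. Assume \textbf{M}, $\E\ln|A_1|=0$ and $\P(|A_1|=1)<1$, and that the maps in the support of $\mu$ have no common fixed point. Then non-zero invariant Radon measures exist, and every such measure is absolutely continuous with respect to Lebesgue measure.
\end{theo}

For example, let $a>1$ and choose $x\mapsto x/a$ or $x\mapsto ax+1$ with equal probabilities. The invariant measure has a density for every $a$, whether $a$ is an integer, a Pisot number or a Liouville number. The density can be quite irregular. Invariance gives $m([-ra^{-n},ra^{-n}])\geq2^{-n}m([-r,r])$, so the density is not locally in $L^p$ when $a^{1-1/p}>2$.

\paragraph{Higher dimensions.}
Let $\Gamma_{\overline\mu}$ be the closed semigroup generated by the support of the law of $A_1$. We consider two classes of linear parts, and one condition on the translations.

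\medskip
\noindent\textbf{Hypothesis S}: \emph{$A_1$ is almost surely a similarity, and $\P(\|A_1\|=1)<1$.}

\smallskip
\noindent\textbf{Hypothesis IP}: \emph{$d\geq2$, and $\Gamma_{\overline\mu}$ is strongly irreducible (no finite union of non-zero proper subspaces is invariant) and proximal (some element has a simple dominant eigenvalue).}

\smallskip
\noindent\textbf{Hypothesis N}: \emph{there is $q\geq1$ such that, for every non-zero linear form $\tilde v$, the variable $\tilde vR_q(0)$ is not almost surely equal to a Borel function of $\Pi_q$.}

\medskip
Under \textbf{S} with commuting linear parts, \textbf{N} holds whenever no proper affine subspace is invariant. Under \textbf{IP}, it holds whenever $B_1$ is not a function of $A_1$, for instance when $B_1$ is non-constant and independent of $A_1$. Both facts are in Lemma~\ref{lem.N}.

\begin{theo}\label{th.main}
Assume \textbf{M}, \textbf{N}, $\lambda_1=0$, and one of \textbf{S}, \textbf{IP}. Then non-zero invariant Radon measures exist. Let $m$ be any of them.
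\begin{enumerate}
\item[(a)] Under \textbf{S}, $m$ is absolutely continuous on $\R^d$.
\item[(b)] Under \textbf{IP}, for every non-zero linear form $\tilde v$, the image $\tilde v_*m$ is an absolutely continuous Radon measure on $\R$.
\end{enumerate}
\end{theo}

Part (b) applies to the unique invariant measure of \cite[Corollary 2]{ABP2} whenever \textbf{N} holds. We do not know whether \textbf{N} can be replaced there by the absence of a common fixed point.

\paragraph{The exponent three is optimal.}
Uniqueness on the line requires only moments of order $2+\varepsilon$ \cite{BBE}. Absolute continuity requires more.

\begin{theo}\label{th.singular}
Let $\xi\geq-1$ be an integer-valued random variable with
\[
\E\xi=0,\qquad\E\xi^2<\infty,\qquad\limsup_{h\to\infty}h^3\,\P(\xi>h)=\infty.
\]
Let $A_1=2^{-\xi}$, and let $B_1$ be uniform on $\{0,1\}$ and independent of $\xi$. Then non-zero invariant Radon measures exist, and every such measure is singular.
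\end{theo}

One may take $\P(\xi>h)\sim ch^{-3}\ln h$, so that all moments of order less than three are finite. Theorems~\ref{th.line} and~\ref{th.singular} thus locate the threshold up to logarithmic factors.

\subsection{Context and prior results}

\paragraph{The contracting regime.}
The stationary law of $x\mapsto\lambda x\pm1$ is singular when $1/\lambda\in(1,2)$ is a Pisot number \cite{Erdos}. It is absolutely continuous for almost every $\lambda\in(1/2,1)$ \cite{Solomyak}, and in fact outside a set of dimension zero \cite{Shmerkin}. Explicit absolutely continuous examples with algebraic parameters were found by Varj\'u \cite{Varju} and Kittle \cite{Kittle}.

Kittle and Kogler \cite{KK} treat systems that contract on average. They obtain a density when the ratio of entropy to Lyapunov exponent is large in terms of a separation rate. A small exponent is not enough by itself: Brieussel and Tanaka \cite{BT} give singular examples with arbitrarily small drift.

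\paragraph{The critical regime in dimension one.}
After \cite{BBE}, attention turned to the behaviour of $m$ at infinity. Buraczewski \cite{Bu} and Brofferio, Buraczewski and Damek \cite{BBD} showed that the dilates of $m$ converge to a measure with radial part $dr/r$. This is a statement about large scales and does not decide whether $m$ has a density. We know of no earlier general result on that question for singular $\mu$.

\paragraph{The critical regime in higher dimension.}
For non-negative matrices, existence and uniqueness are proved in \cite{BPP}, and the tails are studied in \cite{GMX}. For invertible matrices, recurrence is proved in \cite{ABP1}. Local contraction in every direction, and hence uniqueness, is proved in \cite{ABP2}, which was the starting point of the present work. Our proofs do not use uniqueness.

\paragraph{Related methods.}
Harris and Keane \cite{HK} asked when a coin that is biased only at hidden renewal times can be distinguished from a fair coin. Levin, Pemantle and Peres \cite{LPP} proved that it cannot, however strong the bias, if the renewal probabilities are $O(1/n)$. Their theorem is the model for our criterion, and we borrow their use of a conditional second moment over two independent copies. Our exceptional scales do not form a renewal process, and we give a different proof.

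Measuring smoothness one scale at a time is in the spirit of \cite{Kittle,KK}. Conditioned walks are constructed as in \cite{BD,GLP}, and we use them much as they are used for critical branching processes in random environment \cite{AGKV}.

\subsection{Strategy of the proof and organisation of the paper}

We describe the argument informally for $d=1$.

\paragraph{A conditioned perpetuity.}
The variable $X_n^x$ has the law of $R_nx=\Pi_nx+\sum_{k\leq n}\Pi_{k-1}B_k$. Barring cancellation, this sum remains bounded only if the centred walk $S_k=-\ln|\Pi_k|$ remains bounded below. The local structure of $m$ is therefore governed by the series $Z=\sum_k\Pi_{k-1}B_k$, under the law of the walk conditioned to stay non-negative.

\paragraph{Smoothing one scale at a time.}
Given the linear parts, each visit of the walk to level $j$ has a fixed chance of adding to $Z$ an independent random sign of amplitude about $e^{-j}$. The conditioned walk typically visits level $j$ about $j$ times, which smooths $Z$ very efficiently at that scale. However, with probability of order $1/j$ the level is visited only a bounded number of times. Since $\sum1/j$ diverges, we must allow for infinitely many bad scales.

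\paragraph{Two independent copies.}
A scale is bad for two independent walks with probability of order $1/j^2$, which is summable. This suggests a second moment argument. The difficulty is that bad scales come in clusters, and each common bad scale costs a large constant factor. We show that the bad set has gaps of many different orders of magnitude, so that a second walk is very unlikely to reproduce a large part of it.

\paragraph{Organisation of the paper.}
Section~\ref{sec.setting} introduces the random signs and the level walk. Section~\ref{sec.perp} constructs $Z$. Section~\ref{sec.proofs} proves the three theorems, taking for granted the absolute continuity of the perpetuity (Theorem~\ref{th.perp}). That result is proved in Section~\ref{sec.ac}, from the abstract criterion of Theorem~\ref{th.criterion}.

\section{Setting and preliminary results}\label{sec.setting}

Linear forms are written as row vectors. The letters $C,c$ denote positive constants that may change from line to line.

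\subsection{The non-degeneracy hypothesis}

\begin{lemma}\label{lem.N}
Hypothesis \textbf{N} holds in each of the following cases.
\begin{enumerate}
\item[(i)] $\Gamma_{\overline\mu}$ is irreducible and, for some $q$, $R_q(0)$ is not a function of $\Pi_q$.
\item[(ii)] \textbf{S} holds, $\Gamma_{\overline\mu}$ is commutative, and no proper affine subspace is invariant under the support of $\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cV_q$ be the space of forms $\tilde v$ such that $\tilde vR_q(0)$ is almost surely a function of $\Pi_q$. Freezing the last factor of $R_{q+1}$ and using Fubini's theorem gives $\cV_{q+1}\subset\cV_q$. Freezing the first factor gives $\cV_{q+1}A_1\subset\cV_q$ almost surely. So $\cV_q$ is eventually equal to a $\Gamma_{\overline\mu}$-invariant space $\cV$, and \textbf{N} means that $\cV=0$. This settles (i).

In case (ii), the maps $\gamma_1\gamma_2$ and $\gamma_2\gamma_1$ have the same law and the same linear part. Hence $\tilde v\gamma_1\gamma_2(0)=\tilde v\gamma_2\gamma_1(0)$ almost surely for $\tilde v\in\cV$. If $\cV\neq0$, the support of $\mu$ therefore induces commuting affine maps of $\R^d/\cV^\perp$. One of them is a similarity of ratio different from $1$. Its unique fixed point is fixed by all the others, and lifts to an invariant proper affine subspace. This is excluded.
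\end{proof}

\subsection{Marked steps and levels}\label{sec.levels}

Except in Section~\ref{sec.singular}, we work under the assumptions of Theorem~\ref{th.main}. Under \textbf{S}, let $d'=d$ and let $\cT$ be the set of linear similarities. Under \textbf{IP}, let $d'=1$ and let $\cT$ be the set of non-zero row vectors. In both cases $\cT$ is a set of $d'\times d$ matrices, stable under right multiplication by $A_n$, and
\[
|\tilde wT|=|\tilde w|\,\|T\|\qquad(T\in\cT,\ \tilde w\text{ a row vector of }\R^{d'}).
\]
We use three known facts.
\begin{enumerate}
\item[(F1)] There is a bounded Borel function $\psi$ on $\cT$, invariant under multiplication by scalars, with $\E[\ln\|TA_1\|+\psi(TA_1)]=\ln\|T\|+\psi(T)$ for all $T$.
\item[(F2)] $n^{-1/2}\ln\|\Pi_n\|$ converges in law to a centred Gaussian variable of positive variance.
\item[(F3)] Under \textbf{IP}, $\lim\frac1n\E\ln\|\wedge^2\Pi_n\|<0$.
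\end{enumerate}
Under \textbf{S}, (F1) holds with $\psi=0$ and (F2) is the classical central limit theorem. Under \textbf{IP}, (F1) and (F2) are due to Benoist and Quint \cite[Theorem 1.1 and Section 4]{BQ}, who need only a second moment; one applies their results to the transposed matrices. Fact (F3) follows from $\lambda_1=0$ and the simplicity of the top exponent \cite{GRaugi}.

An invariant measure for $\mu$ is invariant for all its convolution powers, and \textbf{M} and (F1) pass to these powers.

\begin{lemma}\label{lem.power}
After replacing $\mu$ by a convolution power, we may assume the following.
\begin{enumerate}
\item[(a)] $B_n=B_n^0+b_n\varepsilon_n$, where $b_n$ is a $d\times p$ matrix. The triples $(A_n,B^0_n,b_n)$ are i.i.d., and $\ln^+(|B_n^0|+\|b_n\|)$ is square integrable. The $\varepsilon_n$ are i.i.d., uniform on $\{\pm1\}^p$, and independent of the triples.
\item[(b)] For some $\kappa>0$, with probability at least $\kappa$,
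\begin{equation}\label{eq.mark}
\kappa|\tilde v|\leq|\tilde vb_n|\leq\kappa^{-1}|\tilde v|\quad\text{for every row vector }\tilde v.
\end{equation}
\item[(c)] $\P(\ln\|A_1\|\leq-1-2\|\psi\|_\infty)\geq1/4$. Under \textbf{IP}, also $\E\ln\|\wedge^2A_1\|<0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(B,A)$ have law $\mu^{*q}$, with $q$ as in \textbf{N}. Let $B',B''$ be conditionally independent copies of $B$ given $A$, and let $\varepsilon$ be an independent uniform sign. The pair
\[
\Bigl(\frac{B'+B''}2+\varepsilon\frac{B'-B''}2,\ A\Bigr)
\]
has law $\mu^{*q}$. By \textbf{N}, the vector $B'-B''$ avoids any given linear hyperplane with positive probability.

Composing $p$ independent maps of this form gives (a) for $\mu^{*pq}$. The $i$-th column of $b_n$ is an independent copy of $(B'-B'')/2$, multiplied by the linear parts of the first $i-1$ factors. Given those factors, it avoids any given hyperplane with positive probability. So for $p\geq d$ the matrix $b_n$ has rank $d$ with positive probability, which gives (b). For large $p$, (c) follows from (F2) and (F3).
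\end{proof}

We make this replacement once and for all. Step $n$ is called \emph{marked} if \eqref{eq.mark} holds. The sequence of triples is the \emph{environment}, and $\cF_n$ is generated by the first $n$ triples and the first $n$ vectors of signs.

Let $W\geq1$ be a constant to be fixed below. The \emph{level} of $T\in\cT$ is
\[
s(T)=-\frac{\ln\|T\|+\psi(T)}W.
\]
Starting from $T$, put $T_n=T\Pi_n$ and $S_n=s(T_n)$. We write $\P_T$ when the starting state matters. Multiplying $T$ by a scalar shifts all levels by a constant. By (F1), $(S_n)$ is a martingale. Its increments satisfy
\[
|S_n-S_{n-1}|\leq\zeta_n:=1+\frac{\ell(A_n)+2\|\psi\|_\infty}W.
\]
The $\zeta_n$ are i.i.d., and $\zeta$ denotes a variable with their law. There is $c_0>0$ such that, for every $T$,
\begin{equation}\label{eq.nd}
\P_T(S_1-S_0\geq c_0)\geq c_0,\qquad\P_T(S_1-S_0\leq-c_0)\geq c_0.
\end{equation}
The first bound follows from Lemma~\ref{lem.power}(c). The second follows from the first, because the increment is centred and has bounded variance.

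\subsection{First passage estimates}

\begin{lemma}\label{lem.passage}
Let $a\leq S_0$ and $\tau=\inf\{n:S_n<a\}$. Then $\tau<\infty$ almost surely and, uniformly in $T$, $a$ and $x\geq0$,
\[
\E(a-S_\tau)\leq C,\qquad\E\,\#\{n<\tau:S_n-a\in[x,x+1]\}\leq C(1+x).
\]
The symmetric statements hold for the upward passage time $\inf\{n:S_n\geq a\}$, where $a\geq S_0$.
\end{lemma}

\begin{proof}
We may take $a=0$. Let $g_N(x)$ be the expected number of times $n<\tau\wedge N$ with $S_n\in[x,x+1]$, and let $O_N=\E S_{\tau\wedge N}^-<\infty$.

Let $f$ be the concave function with $f(0)=0$ and $f'(t)=\min\{3,(x+2-t)^+\}$. For $s\in[x,x+1]$ we have $f(s+y)-f(s)-f'(s)y\leq-\frac12\min\{y^2,1\}$. By \eqref{eq.nd},
\[
c\,g_N(x)\leq f(S_0)-\E f(S_{\tau\wedge N})\leq3(x+2)+3O_N.
\]
Splitting according to the position before the last step gives
\[
O_N\leq\sum_{x=0}^\infty g_N(x)\,\E(\zeta-x)^+.
\]
For fixed $x_0$, \eqref{eq.nd} shows that from $[0,x_0]$ the walk becomes negative within a bounded time with probability bounded below. So $g_N(x)\leq C(x_0)$ for integers $x<x_0$. Hence
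\[
O_N\leq C'(x_0)+C\E\zeta^3+CO_N\sum_{x\geq x_0}\E(\zeta-x)^+.
\]
For large $x_0$ the last term is at most $O_N/2$. Thus $O_N\leq C$ and $g_N(x)\leq C(1+x)$. The martingale $S_{n\wedge\tau}$ is bounded in $L^1$, so it converges. The bound on $g_N$ then forces $\tau<\infty$. Now let $N\to\infty$. The upward case is identical.
\end{proof}

Multiplying $W$ by a constant divides the overshoots by that constant. We fix $W$ so large that both mean overshoots are at most $1/2$. Each overshoot is then smaller than $1$ with probability at least $1/2$.

\section{Construction of the conditioned perpetuity}\label{sec.perp}

\subsection{The conditioned walk}

From now on $\tau=\inf\{n:S_n<0\}$. For $s(T)\geq0$, put $V(T)=s(T)-\E_TS_\tau$. The Markov property gives $V(T)=\E_T[V(T_1);\tau>1]$. Lemma~\ref{lem.passage} gives $s(T)\leq V(T)\leq s(T)+C$, and \eqref{eq.nd} then gives $V\geq c_0^2$. In particular $V(T)\asymp1+s(T)$.

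Let $\Pu_T$ be the probability whose density on $\cF_n$ with respect to $\P_T$ is
\[
\frac{V(T_n)}{V(T)}\,\one_{\{\tau>n\}}.
\]
This density involves only the linear parts. So under $\Pu_T$ the signs are still i.i.d., uniform and independent of the environment.

\begin{lemma}\label{lem.green}
Let $s=s(T)\geq0$, $x\geq0$ and $N\geq1$. Then
\begin{align}
&\E\,\#\{n<\tau:S_n\in[x,x+1)\}\leq C(1+s),\notag\\
&\Eu\#\{n:S_n\in[x,x+1)\}\leq C(1+x),\label{eq.green}\\
&\E(\tau\wedge N)\leq C(1+s)\sqrt N,\qquad\Eu V(T_N)\leq C(1+s)\sqrt N.\label{eq.persist}
\end{align}
In particular $S_n\to\infty$, $\Pu$-almost surely.
\end{lemma}

\begin{proof}
The process $V(T_n)\one_{\{\tau>n\}}$ is a non-negative martingale. So the probability of reaching $[x,x+1)$ before $\tau$ is at most $C(1+s)/(1+x)$. Together with Lemma~\ref{lem.passage}, this gives the first bound, and the second follows by the change of measure.

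The expected number of times $n<\tau$ with $S_n\leq\sqrt N$ is at most $C(1+s)\sqrt N$. Also $\P(\tau>n,S_n>\sqrt N)\leq V(T)/\sqrt N$ for each $n$. This bounds $\E(\tau\wedge N)$. The last bound follows from $\E S_{\tau\wedge N}^2\leq s^2+\E\zeta^2\,\E(\tau\wedge N)$.
\end{proof}

\subsection{Convergence of the series}

\begin{prop}\label{prop.conv}
$\Pu_T$-almost surely, $\sum_n\|\Pi_{n-1}\|(1+|B_n^0|+\|b_n\|)<\infty$. Consequently, for every $x\in\R^d$,
\[
R_nx\longrightarrow Z:=\sum_{n\geq1}\Pi_{n-1}B_n^0+\sum_{n\geq1}\Pi_{n-1}b_n\varepsilon_n.
\]
\end{prop}

\begin{proof}
Given $\cF_{n-1}$, the $n$-th step has density $\Delta_n=V(T_n)\one_{\{S_n\geq0\}}/V(T_{n-1})$ with respect to its original law. Since $V-s$ is bounded, and $S_n<0$ forces $\zeta_n>S_{n-1}$, we have
\begin{equation}\label{eq.density}
|\Delta_n-1|\leq\frac{C\zeta_n}{1+S_{n-1}}.
\end{equation}
Let $\beta_n=\ln(1+|B_n^0|+\|b_n\|)$. By \eqref{eq.green} and \eqref{eq.density},
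\[
\sum_n\Pu(\beta_n>WS_{n-1}/2)\leq C\sum_{x=0}^\infty\E\bigl[1+x+\zeta_1;\ \beta_1>Wx/2\bigr]<\infty.
\]
Also $\Eu\sum_ne^{-WS_n/2}<\infty$ by \eqref{eq.green}. Hence $\sum_n\|T_{n-1}\|e^{\beta_n}<\infty$ almost surely. It remains to show that $\|\Pi_n\|/\|T_n\|$ is almost surely bounded. Under \textbf{S} this ratio is constant.

Assume \textbf{IP}. Let $(Y_n)$ be adapted, with $|Y_n|\leq C\zeta_n$. By \eqref{eq.density}, $\Eu[Y_n^2\mid\cF_{n-1}]$ is bounded and $\Eu[Y_n\mid\cF_{n-1}]-\E[Y_n\mid\cF_{n-1}]\to0$. Apply the strong law for martingales to $S_n-S_{n-1}$, to $\ell(A_n)$ and to $\ln\|\wedge^2A_n\|$. We obtain, $\Pu$-almost surely,
\[
S_n=o(n),\qquad\ell(A_n)=o(n),\qquad\limsup\tfrac1n\ln\|\wedge^2\Pi_n\|<0.
\]
For a row vector $\tilde v$, write $\tilde v\Pi_n=\alpha_nT_n+r_n$ with $r_n\perp T_n$. Then
\[
\frac{|r_n|}{|T_n|}\leq\frac{|\tilde v|\,|T|\,\|\wedge^2\Pi_n\|}{|T_n|^2},\qquad
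|\alpha_{n+1}-\alpha_n|\leq\frac{|r_nA_{n+1}|}{|T_{n+1}|}\leq e^{2\ell(A_{n+1})}\frac{|r_n|}{|T_n|}.
\]
Both quantities decay exponentially, so $|\tilde v\Pi_n|/|T_n|$ is bounded. Let $\tilde v$ run through a basis.
\end{proof}

We write $\nu_T$ for the law of $Z$ under $\Pu_T$.

\section{Proof of the main theorems}\label{sec.proofs}

The central result is the following. Its proof is given in Section~\ref{sec.ac}.

\begin{theo}\label{th.perp}
For every $T\in\cT$ with $s(T)\geq0$, the law of $TZ$ under $\Pu_T$ is absolutely continuous on $\R^{d'}$.
\end{theo}

\subsection{From the perpetuity to the invariant measure}

We need two classical results about the operator $Pf(x)=\E f(\gamma_1x)$.

The first is Lin's theorem \cite{Lin}, also proved in \cite[Proposition 1]{GRaja}. If $\sum_nP^n\one_K=\infty$ everywhere for some compact set $K$, then a non-zero invariant Radon measure exists.

The second is the Chacon--Ornstein theorem \cite[Chapter III]{Foguel}. Let $m$ be invariant and let $f,g\in L^1_+(m)$, with $\sum_nP^ng=\infty$ everywhere. Then $\sum_{n\leq N}P^nf/\sum_{n\leq N}P^ng$ converges $m$-almost everywhere, and its limit $r$ satisfies $\int rg\,dm=\int f\,dm$.

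\begin{prop}\label{prop.transfer}
Non-zero invariant Radon measures exist. Moreover, there is an integer $D\geq1$ with the following property. Let $m$ be an invariant Radon measure, let $T\in\cT$, let $E\subset\R^{d'}$ be compact, and put $F=T^{-1}(E)$. Let $T_n'$ be the positive multiple of $T_n$ with level $D$. Then $m(F)<\infty$. If almost surely $\nu_{T'_n}(R_n^{-1}F)=0$ for all $n\geq0$, then $m(F)=0$.
\end{prop}

\begin{proof}
\emph{Step 1: a lower bound.}
Fix a state $U$ of level $0$ and a closed ball $K$ whose interior has $\nu_U$-measure larger than $1/2$. For each $x$ and all large $n$, Proposition~\ref{prop.conv} gives $\Pu_U(R_nx\in K)\geq1/2$. By \eqref{eq.persist}, $V(U\Pi_n)\leq C\sqrt n$ with $\Pu_U$-probability at least $3/4$. Therefore
\begin{equation}\label{eq.lower}
P^n\one_K(x)\geq V(U)\,\Eu_U\Bigl[\frac{\one_K(R_nx)}{V(U\Pi_n)}\Bigr]\geq\frac c{\sqrt n}\qquad(n\geq n_0(x)),
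\end{equation}
with $c$ independent of $x$. Lin's theorem gives existence. This also holds for the original law, since the divergence of $\sum P^n\one_K$ for a power implies it for $\mu$.

\emph{Step 2: paths that stay non-negative.}
Let $s(T')=D$ and let $F'$ be a closed set with $\nu_{T'}(F')=0$. Fix $\delta>0$ and separate the cases $S_n\leq\delta\sqrt N$ and $S_n>\delta\sqrt N$. By Lemma~\ref{lem.green},
\[
\sum_{n\leq N}\P_{T'}(\tau>n,\ R_nx\in F')\leq C(1+\delta\sqrt N)+\frac C{\delta\sqrt N}\sum_{n\leq N}\Pu_{T'}(R_nx\in F').
\]
Since $F'$ is closed, $\Pu_{T'}(R_nx\in F')\to0$. As $\delta$ is arbitrary, the left side is $o(\sqrt N)$.

\emph{Step 3: cancellation is unlikely.}
Start from $T$. Put $\tau_0=0$ and $\tau_{i+1}=\inf\{n>\tau_i:S_n<S_{\tau_i}-D\}$. Then
\[
N^{-1/2}\sum_{n\leq N}P^n\one_F(x)=\sum_{i\geq0}v_i(N),
\]
where
\[
v_i(N)=N^{-1/2}\sum_{n\leq N}\P(\tau_i\leq n<\tau_{i+1},\ TR_nx\in E).
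\]
Suppose that step $\tau_l+1$ is marked, and let $a_l$ be a column of maximal norm of $T_{\tau_l}b_{\tau_l+1}$. Then $|a_l|\asymp e^{-WS_{\tau_l}}$. We choose $D$ so large that each $|a_l|$ is at least three times all the earlier ones. There is $l_0=l_0(T,E)$ such that $|a_l|>\operatorname{diam}E$ for $l\geq l_0$.

Let $r_i$ be the number of $l\in[l_0,i)$ for which step $\tau_l+1$ is marked. For $n\geq\tau_i$, condition on everything except the $r_i$ signs that multiply the corresponding vectors $a_l$. Two different choices of these signs give values of $TR_nx$ at distance more than $\operatorname{diam}E$. So the conditional probability that $TR_nx\in E$ is at most $2^{-r_i}$.

The variable $r_i$ is $\cF_{\tau_i}$-measurable, and $\E2^{-r_i}\leq(1-\kappa/2)^{i-l_0}$. By \eqref{eq.persist} applied after time $\tau_i$,
\[
v_i(N)\leq C(1-\kappa/2)^{i-l_0}.
\]
Thus $\sum_{n\leq N}P^n\one_F(x)\leq C_F\sqrt N$, with $C_F$ independent of $x$.

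Under the vanishing assumption, $v_i(N)\to0$ for each fixed $i$. This follows from the strong Markov property at $\tau_i$, Step 2 with $T'=T'_{\tau_i}$ and $F'=R_{\tau_i}^{-1}F$, and dominated convergence. In that case $\sum_{n\leq N}P^n\one_F(x)=o(\sqrt N)$ for every $x$.

\emph{Step 4: conclusion.}
Apply the Chacon--Ornstein theorem with $g=\one_K$ and $f=\one_{F\cap K'}$, where $K'$ is any ball. By \eqref{eq.lower} and Step 3, the limit ratio is bounded independently of $K'$. Under the vanishing assumption it is zero. Let $K'$ increase to $\R^d$.
\end{proof}

\subsection{Proof of Theorems~\ref{th.main} and~\ref{th.line}}

Take $T=I$ under \textbf{S} and $T=\tilde v$ under \textbf{IP}. By Proposition~\ref{prop.transfer}, invariant Radon measures exist and $T_*m$ is Radon.

Let $E$ be a compact set of Lebesgue measure zero, and let $F=T^{-1}(E)$. Then $R_n^{-1}F=(T'_n)^{-1}(E')$, where $E'$ is a dilated translate of $E$. Theorem~\ref{th.perp} gives $\nu_{T_n'}(R_n^{-1}F)=0$. Hence $T_*m(E)=0$. By inner regularity, $T_*m$ is absolutely continuous, which proves Theorem~\ref{th.main}.

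Theorem~\ref{th.line} follows from Theorem~\ref{th.main}(a) and Lemma~\ref{lem.N}(ii).\qed

\subsection{Proof of Theorem~\ref{th.singular}}\label{sec.singular}

Here we do not pass to a power. We take $\psi=0$, $W=\ln2$, $p=1$ and $B_n^0=b_n=\kappa=1/2$. Every step is marked. Started from $T=2^{-s}$ with $s\in\Z$, the level $S_n$ is a random walk on $\Z$ with steps distributed as $\xi$.

The walk descends at most one unit at a time. Its downward overshoot is therefore bounded, and the first inequality in the proof of Lemma~\ref{lem.passage} gives the downward half of that lemma. Under \textbf{S}, Section~\ref{sec.perp} and Proposition~\ref{prop.transfer} use only this half and second moments, so they remain valid.

We index laws by the starting level, which is $0$ unless indicated. We have $V(s)=s+1$. It follows that, for $0\leq y\leq s$,
\begin{equation}\label{eq.stay}
\Pu_s(S_n\geq y\text{ for all }n)=\frac{s-y+1}{s+1},
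\end{equation}
and that given this event $(S_n-y)$ has law $\Pu_{s-y}$. Let
\[
\cD=\Bigl\{z\in\R:\ \liminf_{x\to\infty,\ x\in\Z}x^2\operatorname{dist}(2^xz,\Z)=0\Bigr\}.
\]
This set is Lebesgue-null by the Borel--Cantelli lemma. It is invariant under the group of maps $z\mapsto2^az+b$ with $a\in\Z$ and $b\in\Z[1/2]$.

We will show that $\Pu(Z\in\cD)=1$. The Markov property then gives the same conclusion from every starting level, since each level is reached with positive probability. By Proposition~\ref{prop.transfer}, every compact set disjoint from $\cD$ is $m$-null, and the theorem follows.

A \emph{gap} is a pair $x<y$ of visited levels with no visited level between them. For a large integer $h$, let $n=\lfloor2^{h/6}\rfloor$, and let $G_h$ be the number of gaps with $x\leq n$ and $y-x>h$.

\emph{Step 1: it suffices that $G_h\geq1$ for infinitely many $h$.}
By \eqref{eq.green} and the Borel--Cantelli lemma, almost surely each level $z$ is visited $O((1+z)^3)$ times. Consider a gap $(x,y)$ counted by $G_h$. In $Z=\sum_k2^{-S_{k-1}}B_k$, the terms with $S_{k-1}\leq x$ add up to an element of $2^{-x}\Z$. The other terms add up to $O(2^{-y}y^3)$. Hence $x^2\operatorname{dist}(2^xZ,\Z)=O(2^{-h}n^5)$, which tends to $0$. Along such gaps $x\to\infty$ as $h\to\infty$, so $Z\in\cD$.

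\emph{Step 2: $\Eu G_h\geq c\,h^3\,\P(\xi>3h)$ for large $h$.}
Let $M_k=\max_{i\leq k}S_i$. A gap counted by $G_h$ is created at time $k+1$ if
\[
M_k\leq n,\qquad S_{k+1}>M_k+2h,\qquad S_i>M_k+h\ \text{ for all }i>k.
\]
By \eqref{eq.stay} and the definition of $\Pu$,
\begin{equation}\label{eq.gaps}
\Eu G_h\geq h\,\P(\xi>3h)\sum_k\P(\tau>k,\ M_k\leq n,\ M_k-S_k\leq h).
\end{equation}
Let $U(x)$ be the $\P$-probability that $x$ is a value of $M_k$ for some $k<\tau$.

Let $x\geq2h$ and $0\leq y\leq h$. Start the walk at $x$ and count its visits to $x-y$ before it leaves $[0,x]$. Reversing the order of the increments shows that the mean number of visits is at least the probability that the walk from $0$ hits $-y$ before exceeding $x-y$. This probability is at least $1-y/(x+1)\geq1/2$. So the sum in \eqref{eq.gaps} is at least $\frac h2\sum_{x=2h}^nU(x)$.

Let $\sigma_x=\inf\{k:S_k\geq x\}$. Then $\E[S_{\sigma_x}+1;\sigma_x<\tau]=1$, so $U(x)\leq1/(x+1)$. By Lemma~\ref{lem.green}, the event $S_{\sigma_x}>2x$ contributes at most $Cx\,\E[\xi;\xi>x]=o(1)$ to this expectation. Thus $\P(\sigma_x<\tau)\geq c/x$ for large $x$.

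The strict ascending ladder height $H$ has finite mean, because $\xi$ is centred with finite variance \cite[Section XVIII.5]{Feller}. Summing the inequality $\P(\sigma_x<\tau)\leq\sum_{z<x}U(z)\P(H\geq x-z)$ over $1\leq x\leq n$ gives $\sum_{z<n}U(z)\geq c\ln n$. Therefore
\[
\sum_{x=2h}^nU(x)\geq c\ln n-C\ln h\geq c'h,
\]
which proves the claim.

\emph{Step 3: regeneration.}
On $\{G_h\geq1\}$, let $(x,y)$ be the lowest gap counted by $G_h$, and let $\sigma$ be the first visit to $y$. The walk cannot cross a gap downwards. So $\{\sigma=k\}$ is the intersection of an event of $\cF_k$ with $\{S_i\geq S_k\text{ for all }i\geq k\}$. Consequently $(S_{\sigma+i}-y)_{i\geq0}$ has law $\Pu$ given $\{G_h\geq1\}$.

The upper end of any higher gap is visited only after $\sigma$. It is therefore the upper end of a gap of the new path, which is at least as long. Hence
\[
\Eu G_h\leq\Pu(G_h\geq1)\,(1+\Eu G_h).
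\]
By Step 2 and the hypothesis on $\xi$, $\limsup_h\Pu(G_h\geq1)=1$. So almost surely $G_h\geq1$ for infinitely many $h$.\qed

\section{Absolute continuity of the conditioned perpetuity}\label{sec.ac}

\subsection{An abstract absolute continuity criterion}

This subsection does not refer to the affine recursion. Consider a random vector of $\R^{d'}$ of the form
\[
Y=y(\omega)+\sum_na_n(\omega)\varepsilon_n,\qquad\sum_n\|a_n(\omega)\|<\infty.
\]
Here $\omega$ is a random environment and the $a_n$ are $d'\times p$ matrices. The $\varepsilon_n$ are i.i.d., uniform on $\{\pm1\}^p$ and independent of $\omega$.

Fix $W\geq1$ and $\Lambda\geq1$. A matrix $a$ is said to have \emph{scale} $j$ if
\[
\Lambda^{-1}e^{-Wj}|\tilde w|\leq|\tilde wa|\leq\Lambda e^{-Wj}|\tilde w|\quad\text{for every row vector }\tilde w.
\]
Suppose we are given disjoint finite sets of indices $I_j(\omega)$, $j\geq1$, such that $a_n$ has scale $j$ for $n\in I_j$. Put $L_j=|I_j|$. Let $u_j(\omega)\geq0$ be further random variables.

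For $t\geq1$ and a set of positive integers $J=\{j_1<\dots<j_r\}$, define the \emph{cost}
\[
c_t(J)=\ln j_1+\sum_{i\geq2\,:\ j_i-j_{i-1}\geq t}\ln(j_i-j_{i-1}).
\]

\medskip
\noindent\textbf{Standing assumptions.}
For every $\theta\in(0,1)$ there are a constant $C$ and a function $\epsilon$ such that:
\begin{enumerate}
\item[(A1)] for all $t$ and $J$ as above,
\[
\E\bigl[\theta^{L_{j_1}+\dots+L_{j_r}};\ u_{j_i}<t\text{ for all }i<r\bigr]\leq C^re^{-c_t(J)};
\]
\item[(A2)] $\E[\theta^{L_j};\ u_j\geq t]\leq\epsilon(t)/j$ for all $j,t\geq1$, and $\sum_k\epsilon(2^{k/4})<\infty$.
\end{enumerate}
For $r=1$, (A1) reads $\E\theta^{L_j}\leq C/j$.

\begin{theo}\label{th.criterion}
Under (A1) and (A2), the law of $Y$ is absolutely continuous.
\end{theo}

We begin with a deterministic estimate. Fix a Schwartz function $\phi$ with $0\leq\hat\phi\leq1$, such that $\hat\phi(\tilde w)=1$ for $|\tilde w|\leq1/(2\Lambda)$ and $\hat\phi(\tilde w)=0$ for $|\tilde w|\geq1/\Lambda$. Put $\phi_j(x)=e^{Wjd'}\phi(e^{Wj}x)$.

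\begin{lemma}\label{lem.smooth}
There are $\theta\in(0,1)$ and $C_1\geq1$ with the following property. For each $j\geq1$, let $\rho_j$ be the law of a sum of $l_j$ independent terms $a\varepsilon$, where each $a$ is a fixed matrix of scale $j$. Then
\[
\|\rho_1*\dots*\rho_j*\phi_j\|_\infty\leq\|\phi\|_\infty\prod_{i=1}^j(1+C_1\theta^{l_i}).
\]
\end{lemma}

\begin{proof}
We first claim that
\begin{equation}\label{eq.L1}
\|\rho_j*(\phi_j-\phi_{j-1})\|_1\leq C\theta^{l_j}.
\end{equation}
By scaling we may take $j=0$. On the support of $\hat\phi_0-\hat\phi_{-1}$, a matrix $a$ of scale $0$ satisfies $c\leq|\tilde wa|\leq1$. The characteristic function of $a\varepsilon$ is a product of cosines. On that support it is bounded by $e^{-|\tilde wa|^2/2}\leq\theta_0<1$, and its derivatives of order at most $d'$ are uniformly bounded.

By Leibniz's rule, the Fourier transform of the function in \eqref{eq.L1} has Sobolev $H^{d'}$-norm at most $C(1+l_j)^{d'}\theta_0^{l_j}$. Since $\|f\|_1\leq C\|\hat f\|_{H^{d'}}$, the claim holds with $\theta=\theta_0^{1/2}$.

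Next, every probability measure $\rho$ satisfies
\begin{equation}\label{eq.compare}
\|\rho*\phi_{j+1}\|_\infty\leq C\|\rho*\phi_{j-1}\|_\infty.
\end{equation}
By scaling take $j=1$. Choose a non-zero Schwartz function $\chi\geq0$ with $\chi*\phi=\chi$. It is bounded below on some cube, so the mass that $\rho$ gives to any unit cube is at most $C\|\rho*\chi\|_\infty\leq C\|\rho*\phi\|_\infty$. The rapid decay of $\phi_2$ gives \eqref{eq.compare}.

Now put $\rho=\rho_1*\dots*\rho_{j-1}$. Since $\hat\phi_{j+1}=1$ on the support of $\hat\phi_j-\hat\phi_{j-1}$,
\[
\rho*\rho_j*\phi_j=\rho_j*(\rho*\phi_{j-1})+(\rho*\phi_{j+1})*\bigl(\rho_j*(\phi_j-\phi_{j-1})\bigr).
\]
By \eqref{eq.L1} and \eqref{eq.compare}, the supremum norm of the left side is at most $(1+C_1\theta^{l_j})\|\rho*\phi_{j-1}\|_\infty$. The lemma follows by induction.
\end{proof}

Fix these $\theta$ and $C_1$, and put $\eta_j=\theta^{L_j}$. For a large integer $k$, write
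\[
Q=2^k,\qquad t_k=Q^{1/4},\qquad\cB_k=\{1\leq j\leq e^Q:\ \eta_j>k^{-4},\ u_j<t_k\}.
\]
We regard $\cB_k$ as the set of bad scales up to $e^Q$. The main point is part (c) below: on large subsets of $\cB_k$, the cost per point tends to infinity.

\begin{lemma}\label{lem.sparse}
Let $\delta>0$. Almost surely, for all large $k$:
\begin{enumerate}
\item[(a)] $\sum_{j\leq e^Q,\ j\notin\cB_k}\eta_j\leq\delta Q$;
\item[(b)] $|\cB_k|\leq k^6Q$;
\item[(c)] $c_{t_k}(J)\geq|J|\sqrt k/100$ for every $J\subset\cB_k$ with $|J|\geq Q/k$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $j\leq e^Q$ and $j\notin\cB_k$, then $\eta_j\leq k^{-2}\eta_j^{1/2}+\eta_j\one_{\{u_j\geq t_k\}}$. By (A1) for $\theta^{1/2}$ and (A2), the sum in (a) has mean at most $CQ(k^{-2}+\epsilon(2^{k/4}))$. Also $\E|\cB_k|\leq k^4\sum_{j\leq e^Q}\E\eta_j\leq Ck^4Q$. Markov's inequality and the Borel--Cantelli lemma give (a) and (b).

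For (c), let $t=2^i$, where $i$ is an integer in $[k/4,k/2]$, and put $h=\lceil\sqrt k\,t\rceil$. Call $j\in\cB_k$ \emph{$t$-crowded} if $(j,j+e^{2t}]$ contains at least $h$ points of $\cB_k$.

We count the increasing $18$-tuples in $\cB_k$ whose successive differences are at most $e^{2t}$. On $\cB_k$ we have $1\leq k^{1/4}\eta_j^{1/16}$. So (A1), applied to $\theta^{1/16}$, bounds the expected number of these tuples by
\[
Ck^{18/4}\Bigl(\sum_{j\leq e^Q}\frac1j\Bigr)\Bigl(t_k+\sum_{\Delta\leq e^{2t}}\frac1\Delta\Bigr)^{17}\leq Ck^{9/2}Q\,t^{17}.
\]
Each $t$-crowded point is the first entry of at least $\binom h{17}\geq ck^{17/2}t^{17}$ such tuples. The expected number of $t$-crowded points is therefore at most $CQk^{-4}$. The probability that their number exceeds $Q/(2k)$ for some $i$ is at most $Ck^{-2}$. Almost surely this happens for only finitely many $k$.

Take any other large $k$, and let $J\subset\cB_k$ with $r=|J|\geq Q/k$. Fix $i$. At most $r/2$ points of $J$ are $t$-crowded, and $h\leq2\sqrt{kQ}\leq r/4$. So at least $r/4$ points of $J$ are not crowded and have $h$ successors in $J$.

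For each such point, the next $h$ differences in $J$ add up to more than $e^{2t}$. One of them therefore exceeds $e^{2t}/h\geq e^t$. A given difference arises in this way from at most $h$ points. Hence the number $n_i$ of successive differences in $J$ that exceed $\exp(2^i)$ satisfies
\[
n_i\geq\frac r{4h}\geq\frac r{8\sqrt k\,2^i}.
\]
All these differences exceed $t_k$. Each difference $\Delta$ satisfies $\ln\Delta\geq\sum_{i:\,2^i\leq\ln\Delta}2^{i-1}$. There are at least $k/5$ values of $i$, so
\[
c_{t_k}(J)\geq\sum_i2^{i-1}n_i\geq\frac k5\cdot\frac r{16\sqrt k}\geq\frac{r\sqrt k}{100}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th.criterion}]
Take $\delta=1/(40C_1)$. Let $G$ be the event that (a)--(c) hold for all $k\geq k_0$. Its probability tends to $1$ as $k_0\to\infty$. It is therefore enough to show that the measure $\nu_G=\P(\{Y\in\cdot\}\cap G)$ has a density in $L^2$.

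\emph{Step 1: reduction to two environments.}
Let $(\omega',Y')$ be an independent copy of $(\omega,Y)$, and mark its associated objects with primes. Given $\omega$ and $\omega'$, the difference $Y-Y'$ contains $L_j+L_j'$ independent terms of scale $j$, for each $j$. The remaining terms are independent of these. We apply Lemma~\ref{lem.smooth} conditionally and use Fourier inversion:
\[
(2\pi)^{-d'}\int|\hat\nu_G|^2\hat\phi_j=\E\bigl[\one_G\one_{G'}\,\phi_j(Y-Y')\bigr]\leq\|\phi\|_\infty\,\Sigma,
\]
where
\[
\Sigma=\E\Bigl[\one_G\one_{G'}\prod_{j\geq1}(1+C_1\eta_j\eta_j')\Bigr].
\]
If $\Sigma<\infty$, letting $j\to\infty$ gives $\hat\nu_G\in L^2$.

We will show that for $n\geq n_0$, uniformly in $\omega\in G$,
\begin{equation}\label{eq.key}
\E'\Bigl[\one_{G'}\,\eta_n'\prod_{j<n}(1+C_1\eta_j\eta_j')\Bigr]\leq n^{-1/2},
\end{equation}
where $\E'$ integrates over $\omega'$ only. Telescoping the infinite product then gives
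\[
\Sigma\leq(1+C_1)^{n_0}+C_1\sum_{n\geq n_0}n^{-1/2}\,\E\eta_n<\infty.
\]

\emph{Step 2: expansion over the common bad scales.}
Choose $k$ with $e^{Q/2}<n\leq e^Q$, and let $\cB=\cB_k\cap[1,n)$. By (a) for both environments, the factors with $j\notin\cB_k\cap\cB_k'$ contribute at most $e^{2C_1\delta Q}\leq n^{1/10}$. The product of the other factors is at most
\[
(1+C_1)^{|\cB\cap\cB'_k|}=\sum_{J\subset\cB}C_1^{|J|}\,\one_{\{J\subset\cB_k'\}}.
\]
On $\cB_k'$ we have $1\leq k^4\eta'_j$ and $u_j'<t_k$. Applying (A1) to $J\cup\{n\}$ bounds the left side of \eqref{eq.key} by
\begin{equation}\label{eq.sum}
Cn^{1/10}\sum_{J\subset\cB}(C_2k^4)^{|J|}\,e^{-c_{t_k}(J\cup\{n\})},
\end{equation}
for a constant $C_2\geq1$.

\emph{Step 3: the cost dominates.}
Let $J\subset\cB$. By (b), $|J|+1\leq n^{1/10}$ for large $n$. One of the successive differences of $\{0\}\cup J\cup\{n\}$ is then at least $n^{9/10}\geq t_k$. Hence
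\[
c_{t_k}(J\cup\{n\})\geq\tfrac9{10}\ln n.
\]
If $|J|\geq Q/k$, we combine this bound with (c), with weights $8/9$ and $1/9$, and get
\[
c_{t_k}(J\cup\{n\})\geq\tfrac45\ln n+\frac{|J|\sqrt k}{900}.
\]
For large $k$ we have $C_2k^4e^{-\sqrt k/900}\leq k^{-7}$. So, whether or not $|J|\geq Q/k$,
\[
(C_2k^4)^{|J|}e^{-c_{t_k}(J\cup\{n\})}\leq n^{-4/5}\,(C_2k^{11})^{Q/k}\,k^{-7|J|}.
\]
By (b), $\sum_{J\subset\cB}k^{-7|J|}\leq(1+k^{-7})^{k^6Q}\leq e^{Q/k}$. Since $Q\leq2\ln n$, we have $(eC_2k^{11})^{Q/k}=n^{o(1)}$. Thus \eqref{eq.sum} is at most $n^{-7/10+o(1)}$, which proves \eqref{eq.key}.
\end{proof}

\subsection{Application to the affine recursion}

We return to the setting of Section~\ref{sec.levels}. For $j\in\Z$, let $I_j$ be the set of marked steps $n$ with $S_{n-1}\in[j,j+1)$. Put
\[
L_j=|I_j|,\qquad L_j(n)=|I_j\cap[1,n]|,\qquad\sigma_j=\inf\{n:S_n\geq j\},\qquad u_j=S_{\sigma_j}-j.
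\]
For $n\in I_j$, the matrix $a_n=T_{n-1}b_n$ has scale $j$, with a fixed constant $\Lambda$. Under $\Pu_T$ the sets $I_j$ are finite. By Proposition~\ref{prop.conv}, $Y=TZ$ has the form required in Theorem~\ref{th.criterion}. It remains to check (A1) and (A2).

\subsubsection{The walk penalised at one level}

The next lemma concerns the unconditioned walk. It says that the weight $\theta^{L_j}$ acts like an absorbing barrier at level $j$.

\begin{lemma}\label{lem.soft}
Fix $\theta\in(0,1)$. For $j\in\Z$ put $w_n=\theta^{L_j(n)}$. The following bounds hold uniformly in $j$ and in the starting state.
\begin{enumerate}
\item[(a)] $\E\sum_nw_n\one_{\{S_n\in[x,x+1)\}}\leq C(1+|x-j|)$ for $x\in\Z$.
\item[(b)] $\E[w_\sigma|S_\sigma-j|]\leq|S_0-j|+C$ for every bounded stopping time $\sigma$.
\item[(c)] For every integer $j'>\max\{j,S_0\}$ and every $t\geq0$,
\[
\E\bigl[w_{\sigma_{j'}}(1+u_{j'});\ u_{j'}\geq t\bigr]\leq C\,\frac{1+|S_0-j|}{j'-j}\ \E[\zeta^3;\zeta\geq t].
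\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $g_N$ be the supremum, over all starting states, of the expected sum restricted to $n<N$. After the first visit to $[x,x+1)$, run the walk until it first goes below $j+1$ if $x\geq j$, or until it first reaches $[j,\infty)$ if $x<j$. By Lemma~\ref{lem.passage}, the mean number of visits to $[x,x+1)$ up to that time is at most $C(1+|x-j|)$.

By the choice of $W$, the walk is then in $[j,j+1)$ with probability at least $1/2$. The next step is marked with probability at least $\kappa$. Therefore
\[
g_N\leq C(1+|x-j|)+\bigl(1-\tfrac12\kappa(1-\theta)\bigr)g_N,
\]
which gives (a).

(b) For real $y,z$ we have $|y+z|\leq|y|+z\operatorname{sgn}y+2(|z|-|y|)^+$. Since $(w_n)$ is non-increasing and $(S_n)$ is a martingale, (a) gives
\[
\E[w_\sigma|S_\sigma-j|]\leq|S_0-j|+C\sum_{x\in\Z}(1+|x-j|)\,\E(\zeta+1-|x-j|)^+.
\]
The last sum is at most $C\E\zeta^3$.

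(c) For an integer $x<j'$, let $g(x)=\E\sum_{n<\sigma_{j'}}w_n\one_{\{S_n\in[x,x+1)\}}$. Let $\sigma$ be the time of the first visit to $[x,x+1)$. By (b) applied to $\sigma\wedge N$,
\[
\E[w_\sigma;\sigma<\infty]\leq C\,\frac{1+|S_0-j|}{1+|x-j|}.
\]
By (a) and Lemma~\ref{lem.passage}, the weighted number of visits between $\sigma$ and $\sigma_{j'}$ has conditional mean at most $Cw_\sigma\min\{1+|x-j|,\ j'-x\}$. Since $(1+|x-j|)+(j'-x)\geq j'-j$, we obtain
\[
g(x)\leq C(1+|S_0-j|)\min\Bigl\{1,\frac{j'-x}{1+|x-j|}\Bigr\}\leq2C(1+|S_0-j|)\,\frac{j'-x}{j'-j}.
\]
Suppose the step at time $\sigma_{j'}$ starts from $[j'-y,j'-y+1)$, with $y\geq1$, and has overshoot at least $t$. Then $\zeta_{\sigma_{j'}}\geq\max\{t,y-1\}$ and $u_{j'}\leq\zeta_{\sigma_{j'}}$. So the expectation in (c) is at most
\[
\sum_{y\geq1}g(j'-y)\,\E\bigl[1+\zeta;\ \zeta\geq\max\{t,y-1\}\bigr].
\]
Inserting the bound on $g$ and summing over $y$ gives (c).
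\end{proof}

\subsubsection{Proof of Theorem~\ref{th.perp}}

Fix $\theta\in(0,1)$ and $T$ with $s(T)\geq0$. Constants may now depend on $T$.

\emph{Step 1: the last level.}
Let $j\geq1$, and let $T'$ be a state of level $j+u$ with $u\geq0$. Since $V(T_n)\leq|S_n-j|+j+C$, Lemma~\ref{lem.soft}(b) gives
\[
V(T')\,\Eu_{T'}\theta^{L_j}\leq\E_{T'}\bigl[\theta^{L_j(n)}V(T_n);\ \tau>n\bigr]\leq u+C+(j+C)\,\P_{T'}(\tau>n).
\]
Let $n\to\infty$, and apply the result at time $\sigma_j$. For every $\cF_{\sigma_j}$-measurable variable $\Phi\geq0$, we get
\begin{equation}\label{eq.last}
\Eu\bigl[\Phi\,\theta^{L_j}\bigr]\leq C\,\E\bigl[\Phi\,(1+u_j);\ \tau>\sigma_j\bigr].
\end{equation}

\emph{Step 2: the first level.}
On $\{\tau>\sigma_j\}$ we have $L_{-1}(\sigma_j)=0$. So Lemma~\ref{lem.soft}(c), with the penalty at level $-1$, gives for $j>S_0$
\begin{equation}\label{eq.first}
\E\bigl[1+u_j;\ u_j\geq t,\ \tau>\sigma_j\bigr]\leq\frac Cj\,\E[\zeta^3;\zeta\geq t].
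\end{equation}
For the finitely many levels $1\leq j\leq S_0$ we have $u_j\leq S_0$. The same bound then holds with $\one_{\{t\leq S_0\}}$ in place of the last expectation.

Together with \eqref{eq.last}, this proves (A2) with
\[
\epsilon(t)=C\bigl(\E[\zeta^3;\zeta\geq t]+\one_{\{t\leq S_0\}}\bigr).
\]
Indeed, $\sum_k\E[\zeta^3;\zeta\geq2^{k/4}]\leq C\,\E[\zeta^3\ln(2+\zeta)]$, which is finite by \textbf{M}.

\emph{Step 3: the intermediate levels.}
Let $j<j'$. If $u_j\geq j'-j$, then $\sigma_{j'}=\sigma_j$ and $u_{j'}\leq u_j$. Otherwise Lemma~\ref{lem.soft}(c) applies at time $\sigma_j$. Thus
\begin{equation}\label{eq.middle}
\E\bigl[\theta^{L_j(\sigma_{j'})}(1+u_{j'})\bigm|\cF_{\sigma_j}\bigr]\leq C(1+u_j)\times
\begin{cases}(j'-j)^{-1}&\text{if }u_j<j'-j,\\ 1&\text{otherwise.}\end{cases}
\end{equation}
Given $j_1<\dots<j_r$ and $t\geq1$, apply \eqref{eq.last} with $j=j_r$ and
\[
\Phi=\prod_{i<r}\theta^{L_{j_i}(\sigma_{j_{i+1}})}\one_{\{u_{j_i}<t\}}.
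\]
The left side of \eqref{eq.last} then dominates the expectation in (A1). On the right side, enlarge the event $\{\tau>\sigma_{j_r}\}$ to $\{\tau>\sigma_{j_1}\}$, and apply \eqref{eq.middle} successively for $i=r-1,\dots,1$. Whenever $j_{i+1}-j_i\geq t$, the condition $u_{j_i}<t$ puts us in the first case of \eqref{eq.middle}.

What remains is $\E[1+u_{j_1};\tau>\sigma_{j_1}]$, which is at most $C/j_1$ by Step 2 with $t=0$. This proves (A1). Theorem~\ref{th.criterion} now shows that the law of $TZ$ under $\Pu_T$ is absolutely continuous.\qed

\end{document}
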